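\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Fragmentation profiles and the Calabi invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}

\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Cal}{\operatorname{Cal}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\wri}{\operatorname{wr}}
\newcommand{\Arg}{\operatorname{Arg}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\begin{abstract}
For an area-preserving homeomorphism $g$ of the disc, let $\|g\|_\rho$ be the least number of factors, each supported in a disc of area less than $\rho$, whose product is $g$.
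We prove that when $g$ is smooth, $\rho^2\|g\|_\rho$ converges as $\rho\to0$ to a universal positive multiple of $|\Cal(g)|$.
This answers two questions of Le Roux. The lower bound comes from the Upsilon invariant of knots.
We also show that the smallest non-trivial group among Le Roux's normal subgroups is strictly larger than the commutator subgroup, and that none of them contains all hameomorphisms.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background and definition}

Let $\D$ be the closed disc of area one. Let $G$ be the group of area-preserving homeomorphisms of $\D$ that are the identity near the boundary, and $G^\infty$ its subgroup of smooth diffeomorphisms.
Banyaga \cite{Ba} proved that the kernel $\K$ of the Calabi homomorphism $\Cal\colon G^\infty\to\R$ is simple and equals $[G^\infty,G^\infty]$.

A \textit{topological disc} is the image of a closed Euclidean disc in $\D$ under an element of $G$.
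For $0<\rho\leq1$, a \textit{$\rho$-piece} is an element of $G$ supported in a topological disc of area less than $\rho$.
By a theorem of Fathi \cite{Fa}, every $g\in G$ is a product of $\rho$-pieces.
The least number of factors is the \textit{fragmentation norm} $\|g\|_\rho$, and the function $\rho\mapsto\|g\|_\rho$ is the \textit{profile} of $g$.
To each non-increasing function $\varphi\colon(0,1]\to(0,\infty)$, Le Roux \cite{LR} attached the normal subgroup
\[
 N_\varphi=\{\,g\in G\mid \|g\|_\rho=O(\varphi(\rho))\text{ as }\rho\to0\,\}.
\]
He proved that the profile is $O(\rho^{-2})$ for every element of $G^\infty$, and $O(\rho^{-1})$ for every element of $\K$.
The area of the support of $g$ is at most $\rho\|g\|_\rho$, so the smallest non-trivial group of the family is $N_{\varphi_0}$, where $\varphi_0(\rho)=\rho^{-1}$.
He left open whether the bound $\rho^{-2}$ is optimal, and whether $G^\infty\subset N_{\varphi_0}$ \cite[Section 5]{LR}.

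Cristofaro-Gardiner, Humili\`ere, and Seyfaddini \cite{CHS} later proved that $G$ is not simple. By Le Roux's work, it follows that every $N_\varphi$ is proper.
With Mak and Smith \cite{CHMSS1}, they constructed continuous quasi-morphisms that vanish on small discs, and Jia and Webb \cite{JW} found others on the sphere using curve graphs.
These results show that $\|\cdot\|_\rho$ is unbounded for fixed $\rho$.
For a fixed diffeomorphism, however, the defect estimate for the quasi-morphisms of \cite{CHMSS1} gives only a lower bound of order $\rho^{-1}$, as the area of the support already does.

The position of the groups $N_\varphi$ among the other normal subgroups of $G$ has also remained unknown, as noted in \cite[Section 1]{CHMSS2}.
The smallest non-trivial normal subgroup is $[G,G]$ \cite[Proposition 2.2]{CHS}. It is simple, and no geometric characterization of it is known \cite{CHMSS2}. The group $N_{\varphi_0}$ is a natural candidate.

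In this paper we answer both questions of Le Roux, and we compare his groups with $[G,G]$ and with the group of hameomorphisms of Oh and M\"uller \cite{OM}.

\subsection{Principal results}

Our first theorem says that the profile of a diffeomorphism recovers its Calabi invariant up to sign.

\begin{theorem}\label{thm:weyl}
There is a constant $\Lambda\in[1,\infty)$ such that every $g\in G^\infty$ satisfies
\[
 \lim_{\rho\to0}\rho^2\|g\|_\rho=\Lambda\,|\Cal(g)|.
\]
\end{theorem}

The lower bound follows from an inequality that holds at each scale.
Use the coordinates $s=\pi|z|^2\in[0,1]$ and $\theta=(\arg z)/2\pi\in\R/\mathbb{Z}$ on $\D$.
Let $H\in C^1((0,1])$ vanish near $1$, and extend it by zero to $(0,\infty)$.
The \textit{twist} $T_H\in G$ fixes the origin and is given elsewhere by $T_H(s,\theta)=(s,\theta+H'(s))$.

\begin{theorem}\label{thm:twist}
For every such $H$ and every $\rho\in(0,1]$,
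\[
 \Bigl|\sum_{j\geq1}H(j\rho)\Bigr|\leq\rho\,\|T_H\|_\rho+3.
\]
\end{theorem}

To prove it, we turn a fragmentation into a factorization of a braid with many strands, and apply the Upsilon invariant of Ozsv\'ath, Stipsicz, and Szab\'o \cite{OSS}.
The gain over the defect estimate is that each piece contributes in proportion to its area.
Knot invariants were applied to area-preserving maps by Gambaudo and Ghys \cite{GG1} and by Brandenbursky \cite{Br}.
The behavior of Upsilon on braids with few strands is due to Feller and Krcatovich \cite{FK} and to Feller and Hubbard \cite{FH}.

The next two theorems locate the groups $N_\varphi$.

\begin{theorem}\label{thm:commutator}
The group $N_{\varphi_0}/[G,G]$ contains a subgroup isomorphic to $\R$.
In particular, no $N_\varphi$ is equal to $[G,G]$.
\end{theorem}

\begin{theorem}\label{thm:hameo}
For every $\varphi$, there is a hameomorphism with zero Calabi invariant that does not belong to $N_\varphi$.
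\end{theorem}

These use a different tool, a sequence of quasi-morphisms built from an indefinite Hermitian form.
Theorems \ref{thm:weyl} and \ref{thm:twist} are proved in Section \ref{sec:proof1}, and Theorems \ref{thm:commutator} and \ref{thm:hameo} in Section \ref{sec:proof2}.

\section{Applications}

The corollaries below are proved in Section \ref{sec:cor}.

\subsection{Diffeomorphisms}

The first one contains the answers to Le Roux's questions.

\begin{corollary}\label{cor:smooth}
The profile of a non-trivial element $g\in G^\infty$ has exact order $\rho^{-1}$ if $\Cal(g)=0$, and exact order $\rho^{-2}$ otherwise.
Thus $G^\infty\cap N_{\varphi_0}=\K$, and $G^\infty\subset N_\varphi$ if and only if $\rho^{-2}=O(\varphi(\rho))$.
\end{corollary}

\subsection{Inclusions between the groups $N_\varphi$}

Call $\varphi$ \textit{regular} if $\rho\varphi(\rho)$ is non-increasing and $\varphi(\rho/2)=O(\varphi(\rho))$.

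\begin{corollary}\label{cor:order}
Let $\varphi$ be regular and let $\psi$ be any positive non-increasing function.
Then $N_\varphi\subset N_\psi$ if and only if $\varphi=O(\psi)$.
In particular, the groups $N_{\rho^{-\gamma}}$ with $\gamma\geq1$ are pairwise distinct.
\end{corollary}

\subsection{Hofer's norm}

The construction behind Theorem \ref{thm:hameo} also has a consequence for smooth maps.

\begin{corollary}\label{cor:hofer}
For $\rho\leq1/2$, the norm $\|\cdot\|_\rho$ is unbounded on every Hofer ball of positive radius in $G^\infty$.
\end{corollary}

\section{Preliminaries}

\subsection{Conventions and notation}

We put $\lambda=s\,d\theta$, $\omega=d\lambda$, $\D(a)=\{s\leq a\}$, and $x_+=\max\{x,0\}$.
Hamiltonian vector fields are defined by $\omega(X_F,\cdot)=-dF$, and the Calabi invariant of the time-one map of a compactly supported $F$ is $\int_0^1\int_\D F_t\,\omega\,dt$.
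If $H$ is smooth on $[0,1]$, then $T_H$ is the time-one map of $H(s)$, and $\Cal(T_H)=\int_0^1H\,ds$.

The norm $\|\cdot\|_\rho$ is conjugation invariant and non-increasing in $\rho$.
An element of $G$ supported in a topological disc of area less than $a$ is conjugate to one supported in the interior of $\D(a)$ \cite[Section 1]{LR}.
By Moser's argument, $G^\infty$ acts transitively on ordered finite families of disjoint smooth closed discs of given areas in the interior of $\D$.

For $0<a\leq1$ and $g\in G$, let $g^{[a]}$ be the conjugate of $g$ by the homothety $\D\to\D(a)$, extended by the identity.
The map $g\mapsto g^{[a]}$ is a homomorphism, and
\begin{equation}\label{eq:scale}
 \|g^{[a]}\|_{a\rho}\leq\|g\|_\rho,\qquad \Cal(g^{[a]})=a^2\Cal(g)\quad(g\in G^\infty).
\end{equation}

\begin{proposition}[{\cite[Section 5]{LR}}]\label{prop:LR}
For each $g\in\K$ there is $K\geq1$ such that $\rho\|g\|_\rho\leq K$ for all $\rho\in(0,1]$.
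\end{proposition}

Since $g^{[a]}$ is a $\rho$-piece when $\rho\geq a$, we obtain for the same $g$ and $K$
\begin{equation}\label{eq:small}
 \rho\,\|g^{[a]}\|_\rho\leq K\max\{\rho,a\}.
\end{equation}

\subsection{The Upsilon invariant}

For a knot $J\subset S^3$, let $\Upsilon_J\colon[0,2]\to\R$ be its Upsilon invariant and $g_4(J)$ its smooth slice genus.
We write $T(m,m')$ for the positive torus knot. We need only the following facts.

\begin{theorem}[{\cite{OSS}, \cite[Proposition 2.2]{FK}}]\label{thm:upsilon}
\leavevmode
\begin{enumerate}
\item For each $t$, the map $J\mapsto\Upsilon_J(t)$ is a homomorphism on the smooth concordance group. It changes sign under mirroring, and $|\Upsilon_J(t)|\leq t\,g_4(J)$ for $0\leq t\leq1$.
\item For $0\leq i\leq m-1$ and $2i/m\leq t\leq(2i+2)/m$,
\[
 \Upsilon_{T(m,m+1)}(t)=-i(i+1)-\tfrac12m(m-1-2i)t.
\]
\item For $j\geq1$, we have $\Upsilon_{T(m,jm+1)}=j\,\Upsilon_{T(m,m+1)}$.
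\end{enumerate}
\end{theorem}

Fix a real number $M\geq2$, and put $Y(J)=M\Upsilon_J(2/M)$.
Taking $i=\lfloor m/M\rfloor$ in (2) and using (3) gives
\begin{equation}\label{eq:torus}
 Y\bigl(T(m,jm+1)\bigr)=j\Bigl(-m(m-1)+2\sum_{i\geq1}(m-iM)_+\Bigr).
\end{equation}

For oriented links $L,L'$, let $d(L,L')$ be the least number of oriented band moves that turn $L$ into $L'$.
A sequence of $b$ band moves between two knots is a connected cobordism of genus $b/2$.
Hence $|Y(J)-Y(J')|\leq d(J,J')$ by (1). The formula
\[
 Y(L)=\inf_{J\text{ a knot}}\bigl(Y(J)+d(J,L)\bigr)
\]
therefore extends $Y$ to a real-valued $1$-Lipschitz function on links.
One band move turns a split union $J\sqcup J'$ into $J\#J'$, so
\begin{equation}\label{eq:split}
 Y(L\sqcup L')\leq Y(L)+Y(L')+1.
\end{equation}

\subsection{Subadditive invariants of braids}

Let $B_n$ be the braid group, with generators $\sigma_1,\dots,\sigma_{n-1}$.
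For $m\leq n$ we regard $B_m$ as a subgroup of $B_n$, and we write $z_m=(\sigma_1\cdots\sigma_{m-1})^m$ for its full twist.
For $\beta\in B_n$ with closure $\widehat\beta$ and exponent sum $\wri(\beta)$, set
\[
 c_n(\beta)=Y(\widehat\beta)+\wri(\beta).
\]
This function is conjugation invariant.
Inserting a generator is a band move, so
\begin{equation}\label{eq:mono}
 c_n(\beta)\leq c_n(\beta\sigma_i)\leq c_n(\beta)+2,\qquad c_n(1)\leq n-1.
\end{equation}

The following estimate is the main point.
It is a braid counterpart of the normally bounded spectrum condition, which is used to bound fragmentation norms in \cite{MVZ,KO}. Here the exponent sum plays the role of the mean value of a Hamiltonian.

\begin{proposition}\label{prop:piece}
Let $m\leq M$, and let $\alpha\in B_n$ be conjugate to an element of $B_m$.
Then $c_n(\beta\alpha)\leq c_n(\beta)+2m$ for every $\beta\in B_n$.
\end{proposition}

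It follows from two lemmas.

\begin{lemma}\label{lem:subadd}
For $\beta\in B_n$ and $\alpha\in B_m$ with $1\leq m\leq n$,
\[
 c_n(\beta\alpha)\leq c_n(\beta)+c_m(\alpha)+m+1.
\]
\end{lemma}

\begin{proof}
In the standard diagram of $\widehat{\beta\alpha}$, draw $\alpha$ as a box on the $m$ leftmost strands.
For $i=1,\dots,m$ in turn, attach a planar band that joins the $i$-th strand below the box to the $i$-th strand above it.
The first band passes to the left of the box, and each later band runs inside the previous one.
These $m$ oriented band moves produce the split union of $\widehat\beta$ and the closure of the $m$-braid $\alpha$.
Now apply \eqref{eq:split}.
\end{proof}

\begin{lemma}\label{lem:few}
If $1\leq m\leq M$, then $c_m(\alpha)\leq m-1$ for every $\alpha\in B_m$.
\end{lemma}

\begin{proof}
The braid $\beta_j=z_m^j\sigma_1\cdots\sigma_{m-1}$ closes to $T(m,jm+1)$, so $c_m(\beta_j)=m-1$ by \eqref{eq:torus}.
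The element $z_m$ is central and each $\sigma_i^{-1}z_m$ is a positive braid. Hence $\alpha^{-1}\beta_j$ is positive for large $j$, and \eqref{eq:mono} gives $c_m(\alpha)\leq c_m(\beta_j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:piece}]
Conjugating $\alpha$ and $\beta$ by the same element, we may assume that $\alpha\in B_m$.
The two lemmas then give the inequality.
\end{proof}

By Lemma \ref{lem:subadd} with $m=n$, the sequence $c_n(\beta^j)+n+1$ is subadditive in $j$. It is $O(j)$ by \eqref{eq:mono}.
Thus $\bar c_n(\beta)=\lim_{j\to\infty}c_n(\beta^j)/j$ exists and
\begin{equation}\label{eq:bar}
 \bar c_n(\beta)\leq c_n(\beta)+n+1.
\end{equation}
The function $\bar c_n$ is conjugation invariant, homogeneous for non-negative powers, and subadditive on commuting pairs.

\begin{proposition}\label{prop:full}
Let $y_1,\dots,y_r\in B_n$ commute, with $y_l$ conjugate to $z_{m_l}$. Then for all integers $e_1,\dots,e_r$,
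\[
 \bar c_n(y_1^{e_1}\cdots y_r^{e_r})=2\sum_le_l\sum_{i\geq1}(m_l-iM)_+.
\]
\end{proposition}

\begin{proof}
Multiplying $z_m^{\pm j}$ by $\sigma_1^{\pm1}\cdots\sigma_{n-1}^{\pm1}$ gives a braid that closes to $T(m,jm+1)$ or to its mirror image.
So \eqref{eq:torus} and \eqref{eq:mono} give $\bar c_n(z_m^{\pm1})=\pm2\sum_i(m-iM)_+$.
Subadditivity yields the inequality $\leq$, both for $y=\prod y_l^{e_l}$ and for $y^{-1}$.
Since $\bar c_n(y)+\bar c_n(y^{-1})\geq\bar c_n(1)=0$, both inequalities are equalities.
\end{proof}

\section{Approximation by braids}\label{sec:braids}

Let $q$ be a positive integer and $n=q^2$. Divide $\D$ into the $n$ closed cells
\[
 \{(l-1)/q\leq s\leq l/q,\ (j-1)/q\leq\theta\leq j/q\},\qquad 1\leq l,j\leq q.
\]
They have area $1/n$, and their diameters tend to zero uniformly as $q\to\infty$.
Let $X_q$ be the set of their centers $(s_l,(j-\frac12)/q)$, where $s_l=(l-\frac12)/q$.
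A closed set of area less than $\rho$ contains at most $\rho n$ points of $X_q$ once $q$ is large.

A homeomorphism of $\D$ that fixes $\partial\D$ pointwise and preserves $X_q$ has a class in the mapping class group of $(\D,X_q)$, which we identify with $B_n$.
Call it \textit{$m$-local} if it is the identity outside the interior of a closed Jordan domain that contains at most $m$ points of $X_q$.
The class of an $m$-local homeomorphism is conjugate to an element of $B_m$.
The homeomorphisms constructed in this section need not preserve area.

The first lemma is a supported version of Lax's approximation theorem \cite{La}.

\begin{lemma}\label{lem:lax}
Let $f\in G$ be a $\rho$-piece. For all large $q$ there is a $\lfloor\rho n\rfloor$-local homeomorphism $f_q$, such that $f_q\to f$ uniformly as $q\to\infty$.
\end{lemma}

\begin{proof}
Choose a topological disc $D$ of area less than $\rho$ with $\supp f$ in its interior.
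Choose a smooth function $\chi\colon\D\to[0,1]$, compactly supported in that interior and equal to $1$ near $\supp f$.
Let $U$ be the union of the cells that meet $\supp f$. Then $f(U)=U$.
Since $f$ preserves area, the images of any $b$ cells of $U$ meet at least $b$ cells of $U$.
Hall's marriage theorem gives a permutation $\tau$ of $X_q\cap U$ such that the image of the cell of $x$ meets the cell of $\tau(x)$.
Extend $\tau$ by the identity to $X_q$. Then $\delta_q=\max_{x\in X_q}|f(x)-\tau(x)|$ tends to zero.

Choose orthonormal coordinates $(y_1,y_2)$ such that $y_1$ is injective on $f(X_q)$ and $y_2$ is injective on $X_q$.
There are smooth functions $u_1,u_2\colon\R\to[-\delta_q,\delta_q]$ such that, for all $x\in X_q$,
\[
 u_1\bigl(y_1(fx)\bigr)=y_2(\tau x)-y_2(fx),\qquad
 u_2\bigl(y_2(\tau x)\bigr)=y_1(\tau x)-y_1(fx).
\]
Let $f_q$ be $f$ followed by the time-one maps of $\chi u_1(y_1)\partial_{y_2}$ and $\chi u_2(y_2)\partial_{y_1}$, in this order.
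For large $q$, we have $\chi=1$ on the $2\delta_q$-neighborhood of $U$, so $f_q(x)=\tau(x)$ for $x\in X_q\cap U$.
The other points of $X_q$ are fixed by all three maps.
Finally, $f_q$ is supported in the interior of $D$ and is within $2\delta_q$ of $f$.
\end{proof}

The second lemma adapts the fragmentation of $C^0$-small maps along strips \cite{LR} to braids.

\begin{lemma}\label{lem:small}
Fix $\rho\in(0,1]$. Let $w_q$ be homeomorphisms that fix $\partial\D$ pointwise, preserve $X_q$, and converge uniformly to $\id$.
For large $q$, the map $w_q$ is a product of $m_i$-local homeomorphisms with $m_i\leq\rho n$ and $\sum_im_i\leq2n$.
\end{lemma}

\begin{proof}
Cut $\D$ into regions of area less than $\rho$ by finitely many vertical chords $\ell_j$ that avoid $\bigcup_qX_q$.
Surround these chords by disjoint closed vertical strips $S_j\subset\D$ of area less than $\rho$.
For large $q$, the arc $w_q(\ell_j)$ is a crosscut of $S_j$ with the same endpoints as $\ell_j$.

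Since $w_q$ preserves $X_q$, the arcs $\ell_j$ and $w_q(\ell_j)$ avoid $X_q$ and have equally many points of $X_q$ on their left.
The same is then true within the interior of $S_j$.
By the Schoenflies theorem, there is a homeomorphism $v_j$ that agrees with $w_q$ on $\ell_j$ and is the identity outside the interior of $S_j$.
After composing it with homeomorphisms supported in the two sides of $w_q(\ell_j)$ in $S_j$, we may assume that $v_j$ preserves $X_q$.

Now $(\prod_jv_j)^{-1}w_q$ fixes every chord pointwise. It is therefore the product of its restrictions to the regions, each extended by the identity.
Every point of $X_q$ lies in exactly one region and in at most one strip, which gives the bound $2n$.
\end{proof}

\section{Proof of Theorems \ref{thm:weyl} and \ref{thm:twist}}\label{sec:proof1}

\subsection{Proof of Theorem \ref{thm:twist}}

\begin{proof}
Write $T_H=f_1\cdots f_N$, where the $f_i$ are $\rho$-pieces and $N=\|T_H\|_\rho$.
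Take $q$ large and $n=q^2$, and define $c_n$ using $M=\rho n$.

We first approximate $T_H$ by a twist that preserves $X_q$.
Put $r_l=\lfloor qH'(s_l)\rfloor$, so that $r_q=0$ for large $q$.
For $1\leq l<q$, let $\eta_l$ be the continuous function that equals $1$ on $[0,s_l]$, equals $0$ on $[s_{l+1},1]$, and is affine in between.
Set
\[
 T_q(s,\theta)=\Bigl(s,\ \theta+\frac1q\sum_{l=1}^{q-1}(r_l-r_{l+1})\eta_l(s)\Bigr).
\]
This map rotates the circle $s=s_l$ by $r_l/q$, so it preserves $X_q$.
Its angle function converges to $H'$ uniformly on compact subsets of $(0,1]$, and all twists preserve the discs $\D(a)$. Hence $T_q\to T_H$ uniformly.

The maps $y_l(s,\theta)=(s,\theta+\eta_l(s))$ commute, and $y_l$ is a Dehn twist about a circle that encloses $lq$ points of $X_q$.
We choose the identification with $B_n$ so that $y_l$ is conjugate to $z_{lq}$ rather than to its inverse.
Put $P(s)=\sum_{j\geq1}(s-j\rho)_+$.
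Since $T_q^q=\prod_ly_l^{r_l-r_{l+1}}$, Proposition \ref{prop:full} and summation by parts give
\[
 \frac{\bar c_n(T_q)}{2n}=\sum_{l=1}^{q-1}\frac{r_l-r_{l+1}}q\,P\Bigl(\frac lq\Bigr)
 =\sum_{l=1}^{q}\frac{r_l}q\Bigl(P\Bigl(\frac lq\Bigr)-P\Bigl(\frac{l-1}q\Bigr)\Bigr).
\]
The function $P$ is Lipschitz on $[0,1]$ and vanishes on $[0,\rho]$. Therefore
\begin{equation}\label{eq:limit}
 \lim_{q\to\infty}\frac{\bar c_n(T_q)}{2n}=\int_\rho^1H'P'\,ds=-\sum_{j\geq1}H(j\rho).
\end{equation}

Next we bound $\bar c_n(T_q)$ from above.
Let $f_{i,q}$ be the approximations of $f_i$ given by Lemma \ref{lem:lax}, and define $w_q$ by $T_q=f_{1,q}\cdots f_{N,q}\,w_q$.
Then $w_q$ preserves $X_q$ and converges uniformly to $\id$, so Lemma \ref{lem:small} applies to it.
Applying Proposition \ref{prop:piece} once for each $f_{i,q}$ and once for each factor of $w_q$, we get
\[
 c_n(T_q)\leq c_n(1)+2N\rho n+4n.
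\]
By \eqref{eq:mono} and \eqref{eq:bar}, it follows that $\bar c_n(T_q)\leq2N\rho n+6n$.
With \eqref{eq:limit}, this gives $-\sum_jH(j\rho)\leq N\rho+3$.
The same argument for $T_{-H}=T_H^{-1}$ gives the bound with the other sign.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weyl}}

\begin{proof}
Fix $g\in G^\infty$ and put $F(\rho)=\rho^2\|g\|_\rho$. We first show that $F$ has a finite limit.
For $p=2,3$, write $g=u_p\,(g^{[1/p]})^{p^2}$.
By \eqref{eq:scale}, both $u_p$ lie in $\K$. Let $K$ be a constant for both of them in Proposition \ref{prop:LR}.
Then $\|g\|_{\rho/p}\leq Kp/\rho+p^2\|g\|_\rho$, that is,
\[
 F(\rho/p)\leq F(\rho)+K\rho/p.
\]
Iterating, we obtain $F(\rho_0/b)\leq F(\rho_0)+K\rho_0$ for every $\rho_0\in(0,1]$ and every integer $b=2^i3^j$.
The ratio of consecutive integers of this form tends to $1$, because $\log3/\log2$ is irrational.
Since $\|g\|_\rho$ is monotone in $\rho$, we conclude that
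\[
 \limsup_{\rho\to0}F(\rho)\leq F(\rho_0)+K\rho_0.
\]
Letting $\rho_0\to0$ along a sequence that realizes the lower limit shows that $F$ converges to a finite number.

By Proposition \ref{prop:LR}, this limit depends only on $x=\Cal(g)$. Call it $L(x)$.
The function $L$ is even and subadditive, and \eqref{eq:scale} gives $L(a^2x)\leq a^2L(x)$ for $0<a\leq1$.
Every $b>0$ is a positive integer multiple of such an $a^2$, so $L(bx)\leq bL(x)$.
Applying this to $b^{-1}$ as well gives equality. Thus $L(x)=\Lambda|x|$ with $\Lambda=L(1)$.

Finally, take a smooth $H$ with compact support in $(0,1)$ and $\int H=1$.
Theorem \ref{thm:twist} gives $\rho^2\|T_H\|_\rho\geq\rho\sum_jH(j\rho)-3\rho$, and the right-hand side tends to $1$.
Hence $\Lambda\geq1$.
\end{proof}

\section{Quasi-morphisms from twisted one-forms}\label{sec:qm}

The \textit{defect} of a quasi-morphism $\nu$ is $\sup_{g,h}|\nu(gh)-\nu(g)-\nu(h)|$.
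A homogeneous quasi-morphism is conjugation invariant and additive on commuting elements, and its absolute value on a commutator is at most its defect.
We use the following extension theorem.

\begin{theorem}[{\cite[Theorem 1.7, Proposition 1.4]{EPP}}]\label{thm:EPP}
Let $\nu$ be a homogeneous quasi-morphism on $G^\infty$. Suppose that, for some $a>0$, it vanishes on all diffeomorphisms supported in smooth discs of area less than $a$.
Then $\nu$ extends to a $C^0$-continuous homogeneous quasi-morphism on $G$.
\end{theorem}

The goal of this section is to prove two propositions.

\begin{proposition}\label{prop:qm}
For each $\kappa\in\{3/2,2,3,4,\dots\}$ there is a homogeneous quasi-morphism $\nu_\kappa\colon G\to\R$ with the following properties.
\begin{enumerate}
\item Its defect is at most $\kappa$.
\item It vanishes on $3/(4\kappa)$-pieces.
\item If $H$ is smooth on $[0,1]$, then $\nu_\kappa(T_H)=-\kappa\sum_{j\geq1}H(j/\kappa)$.
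\item For each integer $k\geq2$ and each $g\in G^\infty$, we have $\nu_k(g^{[3/(2k)]})=\nu_{3/2}(g)$.
\end{enumerate}
\end{proposition}

The link quasi-morphisms of \cite{CHMSS1} have properties similar to (1)--(3), but they are Lipschitz for Hofer's norm.
The next statement rules this out for $\nu_{3/2}$, and it is the reason for our construction.

\begin{proposition}\label{prop:three}
There is $c_0>0$ such that every non-trivial $f\in\K$ has three conjugates $f_1,f_2,f_3$ in $G^\infty$ with $|\nu_{3/2}(f_1f_2f_3)|\geq c_0$.
\end{proposition}

We define $\nu_\kappa$ as a rotation number for an indefinite unitary group, as Barge and Ghys \cite{BG} did for the symplectic group.
The Hermitian space is a continuous analogue of the space of the Burau representation, as it is used in \cite{GG2}.

\subsection{The Hermitian space}

Let $p$ be the largest integer less than $\kappa$.
Let $V$ be the space of smooth complex one-forms $\alpha$, compactly supported in the interior of $\D$, such that $d\alpha=2\pi i\kappa\,\lambda\wedge\alpha$.
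It carries the Hermitian form
\[
 Q(\alpha,\tilde\alpha)=2\pi i\int_\D\alpha\wedge\overline{\tilde\alpha}.
\]
For $g\in G^\infty$, write $(g^{-1})^*\lambda-\lambda=dS$, where $S=0$ near $\partial\D$. Then
\[
 g\cdot\alpha=e^{-2\pi i\kappa S}(g^{-1})^*\alpha
\]
defines an action of $G^\infty$ on $V$ that preserves $Q$.
If $g$ is supported in $\D(a)$, it fixes every form supported outside $\D(a)$.

Write $\alpha=u\,d\theta+v\,ds$, and let $u_j(s)$ and $v_j(s)$, for $j\in\mathbb{Z}$, be the Fourier coefficients of $u$ and $v$ in $\theta$.
The equation that defines $V$ reads
\begin{equation}\label{eq:modes}
 u_j'=2\pi i(j-\kappa s)v_j.
\end{equation}

\begin{lemma}\label{lem:Q}
For $\alpha,\tilde\alpha\in V$, put $U_j=u_j\overline{\tilde u_j}$, extended by zero to $\R$. Then
\[
 Q(\alpha,\tilde\alpha)=\kappa\sum_{j\in\mathbb{Z}}\int_\R\frac{U_j(j/\kappa)-U_j(s)}{(j-\kappa s)^2}\,ds.
\]
\end{lemma}

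\begin{proof}
Near the origin, $u=O(\sqrt s)$ and $v=O(1/\sqrt s)$. Parseval's identity and \eqref{eq:modes} give
\[
 Q(\alpha,\tilde\alpha)=2\pi i\sum_j\int_0^1\bigl(v_j\overline{\tilde u_j}-u_j\overline{\tilde v_j}\bigr)ds=\sum_j\int_\R\frac{U_j'}{j-\kappa s}\,ds,
\]
and each $U_j$ is Lipschitz on $\R$.
Moreover, $U_j-U_j(j/\kappa)=O((j-\kappa s)^2)$ near $j/\kappa$.
For $1\leq j\leq p$ this follows from \eqref{eq:modes}. For $j=0$ it holds because $u_0=O(s)$ by Stokes' theorem. For all other $j$, the function $U_j$ vanishes near $j/\kappa$.
Integrating by parts gives the formula.
\end{proof}

Fix a smooth function $\chi\colon\R\to[0,1]$, supported in $(-\frac14,\frac14)$ and equal to $1$ near $0$.
Define $C>0$ by $C^2\int_\R(1-\chi(y)^2)y^{-2}dy=1$.
For $1\leq j\leq p$, let $e_j\in V$ be the form with $u=C\chi(\kappa s-j)e^{2\pi ij\theta}$.
Its component $v$ is determined by \eqref{eq:modes}, and it is smooth because $\chi$ is constant near $0$.
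By Lemma \ref{lem:Q}, the $e_j$ are orthonormal for $Q$.
Let $V_+$ be their span and $V_-$ its $Q$-orthogonal complement, so that $V=V_+\oplus V_-$.

Put $\ell_j(\alpha)=u_j(j/\kappa)/C$.
Lemma \ref{lem:Q} shows that $Q$ is negative definite on $\bigcap_{j=1}^p\ker\ell_j$, which has codimension $p$.
So $Q$ is not positive semidefinite on any subspace of dimension $p+1$. It follows that $Q$ is negative definite on $V_-$.

\subsection{Proof of Proposition \ref{prop:qm}}

\begin{proof}
Give $V_\pm$ the norms $\sqrt{\pm Q}$. Write the action of $g$ in blocks, with
\[
 \A(g)\colon V_+\to V_+,\qquad\mathsf B(g)\colon V_-\to V_+,\qquad\mathsf C(g)\colon V_+\to V_-.
\]
Since $Q$ is positive definite on $gV_+$, the map $\A(g)$ is invertible and $\|\mathsf C(g)\A(g)^{-1}\|<1$.
For $x\in V_-$ and $y=\A(g)^{-1}\mathsf B(g)x$, we have $g(y-x)\in V_-$, so $Q(y-x,y-x)\leq0$.
Thus $\|\A(g)^{-1}\mathsf B(g)\|\leq1$. Consequently
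\[
 \A(g)^{-1}\A(gh)\A(h)^{-1}=1+\A(g)^{-1}\mathsf B(g)\,\mathsf C(h)\A(h)^{-1}
\]
has eigenvalues $\mu_1,\dots,\mu_p$ in the open right half-plane.

Every $g\in G^\infty$ is joined to $\id$ by a smooth isotopy in $G^\infty$, unique up to homotopy, by Smale's theorem \cite{Sm} and Moser's argument.
Let $r(g)$ be the variation of the argument of $\det\A$ along this isotopy. By continuity,
\begin{equation}\label{eq:cocycle}
 r(gh)-r(g)-r(h)=\sum_{j=1}^p\Arg\mu_j,\qquad|\Arg\mu_j|<\pi/2.
\end{equation}
Hence $\nu_\kappa(g)=\lim_{m\to\infty}r(g^m)/(2\pi m)$ is a homogeneous quasi-morphism on $G^\infty$.
It satisfies $|r-2\pi\nu_\kappa|\leq p\pi/2$, so its defect is at most $p<\kappa$.

An isotopy supported in $\D(3/(4\kappa))$ fixes $V_+$ pointwise, so $r$ vanishes along it.
By conjugation invariance and Theorem \ref{thm:EPP}, the function $\nu_\kappa$ extends continuously to $G$.
Properties (1) and (2) follow, since an element of $G$ supported in the interior of $\D(a)$ is a uniform limit of elements of $G^\infty$ supported there.

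For $g=T_H$ we have $S=H-sH'$. So $T_H$ multiplies $u_j$ by $e^{-2\pi i\Phi_j}$, where $\Phi_j=\kappa H+(j-\kappa s)H'$.
By Lemma \ref{lem:Q}, the matrix $\A(T_H)$ is diagonal, with entries
\begin{equation}\label{eq:diag}
 e^{-2\pi i\kappa H(j/\kappa)}\cdot C^2\kappa\int_\R\frac{1-e^{-2\pi i(\Phi_j(s)-\Phi_j(j/\kappa))}\chi(\kappa s-j)^2}{(j-\kappa s)^2}\,ds.
\end{equation}
The second factor has real part at least $1$, whatever $H$ is. Applying this along the isotopy $T_{tH}$ proves (3).

For (4), put $a=3/(2k)$.
The forms $e_2,\dots,e_p$ for $\kappa=k$ are supported outside $\D(a)$, so $\det\A(g^{[a]})=Q(g^{[a]}e_1,e_1)$.
The homothety $\D\to\D(a)$ pulls $k\lambda$ back to $\frac32\lambda$, and pulls $e_1$ back to the form $e_1$ for $\kappa=3/2$.
It preserves $Q$ and intertwines the actions of $g^{[a]}$ and $g$. So the two determinants agree along every isotopy.
\end{proof}

\subsection{Proof of Proposition \ref{prop:three}}

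In this subsection $\kappa=3/2$. Thus $p=1$, and we write $e=e_1$, $\ell=\ell_1$, $\nu=\nu_{3/2}$, and $\A(g)=Q(ge,e)$.

Let $W$ be the completion of $V_-$ for the inner product $\langle x,y\rangle=-Q(x,y)$, and let $\mathbb B$ be its closed unit ball, with center $o$.
Each $g\in G^\infty$ is bounded for the Hilbert norm $(2|Q(\alpha,e)|^2-Q(\alpha,\alpha))^{1/2}$ on $V$, because $Q(g\alpha,e)=Q(\alpha,g^{-1}e)$.
So $G^\infty$ acts on $\mathbb Ce\oplus W$ preserving $Q$, and it acts by homeomorphisms on $\mathbb B$ through the formula
\[
 g(e+x)=\A(g)\bigl(1-\langle x,g^{-1}o\rangle\bigr)(e+gx).
\]
Since $Q(e+x,e+y)=1-\langle x,y\rangle$, the invariance of $Q$ gives
\[
 1-\langle gx,go\rangle=\frac{1-\|go\|^2}{1-\langle x,g^{-1}o\rangle}.
\]
We also have $\|x-y\|^2\leq2|1-\langle x,y\rangle|$ on $\mathbb B$. These two facts give the following contraction property:
\begin{equation}\label{eq:contract}
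 \text{if }g_m^{\pm1}o\to\zeta,\quad\|\zeta\|=1,\quad x_m\to x\neq\zeta,\quad\text{then }g_m^{\pm1}x_m\to\zeta.
\end{equation}

Put $\vartheta(x,y)=\Arg(1-\langle x,y\rangle)\in[-\frac\pi2,\frac\pi2]$, with $\vartheta(x,x)=0$.
This function is antisymmetric, and it is continuous except on the diagonal of the unit sphere.
Consider the Cartan angle
\[
 \Theta(x,y,z)=\vartheta(x,y)+\vartheta(y,z)+\vartheta(z,x).
\]
The product $(1-\langle x,y\rangle)(1-\langle y,z\rangle)(1-\langle z,x\rangle)$ changes by a positive factor under $g$, so $\Theta$ is invariant modulo $2\pi$.
By connectedness it is invariant on the open ball. By continuity it is invariant on triples of distinct points of $\mathbb B$, and it vanishes on all other triples.
Equation \eqref{eq:cocycle} now reads
\begin{equation}\label{eq:cocycle1}
 r(gh)-r(g)-r(h)=\vartheta(ho,g^{-1}o)=\Theta(o,go,gho).
\end{equation}

\begin{lemma}\label{lem:xi}
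There are a unit vector $\xi\in\mathbb B$ and an element $T\in G^\infty$ such that $T^mo\to\xi$ as $m\to\pm\infty$.
Moreover, the orbit $\K\xi$ contains points $\xi_1,\xi_2,\xi_3$ with $\Theta(\xi_1,\xi_2,\xi_3)\neq0$.
\end{lemma}

\begin{proof}
For $x\in V_-$, the vector $\ell(x)e-x$ lies in $\ker\ell$, where $Q\leq0$. Hence $|\ell(x)|\leq\|x\|$, and there is $\xi\in\mathbb B$ with $\ell(e+x)=1-\langle x,\xi\rangle$.
Let $T=T_H$, where $H$ is smooth and equals $(s-\frac23)^2$ near $s=\frac23$. Then $T$ preserves $\ell$, so
\[
 1=\ell(T^me)=\A(T^m)\bigl(1-\langle T^mo,\xi\rangle\bigr).
\]
Near $s=\frac23$ we have $\Phi_1=-\frac32(s-\frac23)^2$.
By \eqref{eq:diag}, for some $\varepsilon>0$, the real part of $\A(T^m)$ is at least a positive constant times $\int_{-\varepsilon}^\varepsilon(1-\cos(3\pi my^2))y^{-2}dy$. This tends to infinity with $|m|$.
Therefore $\langle T^mo,\xi\rangle\to1$, which proves the first assertion.

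Define the bounded function $b(g)=\Theta(o,go,g\xi)+\Theta(o,g\xi,\xi)$.
By invariance, $b(h)=\Theta(go,gho,gh\xi)+\Theta(go,gh\xi,g\xi)$. Expanding in terms of $\vartheta$ gives
\[
 b(g)+b(h)-b(gh)=\Theta(o,go,gho)-\Theta(\xi,g\xi,gh\xi).
\]
Suppose that $\Theta$ vanishes on $\K\xi$. Then $r+b$ is a homomorphism on $\K$ by \eqref{eq:cocycle1}, and it is zero because $\K$ is perfect.
So $\nu$ vanishes on $\K$. This contradicts Proposition \ref{prop:qm}(3), applied to a smooth function with zero integral that does not vanish at $2/3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
Write $\xi_i=a_i\xi$ with $a_i\in\K$, and put $\Theta_0=\Theta(\xi_1,\xi_2,\xi_3)$. The three points are distinct.
So the simple group $\K$ acts non-trivially, and hence faithfully, on $\K\xi$.
After conjugating $f$, we may assume that $f\xi\neq\xi$. Put
\[
 f_{i,m}=a_iT^mfT^{-m}a_i^{-1}.
\]
By \eqref{eq:contract}, $T^{-m}a_i^{-1}o\to\xi$ as $m\to\infty$. Applying $f^{\pm1}$ gives sequences whose limits differ from $\xi$.
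A second use of \eqref{eq:contract} then shows that $f_{i,m}^{\pm1}o\to\xi_i$.

Let $i_1,\dots,i_L$ be indices with $i_l\neq i_{l+1}$.
Induction on $l$, using \eqref{eq:contract}, gives $(f_{i_1,m}\cdots f_{i_l,m})^{-1}o\to\xi_{i_l}$. By \eqref{eq:cocycle1},
\[
 r(f_{i_1,m}\cdots f_{i_L,m})-\sum_{l=1}^Lr(f_{i_l,m})\longrightarrow\sum_{l=1}^{L-1}\vartheta(\xi_{i_{l+1}},\xi_{i_l}).
\]
Apply this to the $j$-th powers of $h_m=f_{1,m}f_{2,m}f_{3,m}$ and $h_m'=f_{1,m}f_{3,m}f_{2,m}$.
The two limits are within $\pi/2$ of $-j\Theta_0$ and $j\Theta_0$ respectively, and the sums $\sum_lr(f_{i_l,m})$ are equal.
Since $|r-2\pi\nu|\leq\pi/2$, we obtain
\[
 \limsup_{m\to\infty}\bigl|2\pi j\bigl(\nu(h_m)-\nu(h_m')\bigr)+2j\Theta_0\bigr|\leq2\pi
\]
for every $j\geq1$. Hence $\nu(h_m)-\nu(h_m')\to-\Theta_0/\pi$.
For large $m$, one of $h_m$ and $h_m'$ satisfies the required inequality with $c_0=|\Theta_0|/(4\pi)$.
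\end{proof}

\section{Proof of Theorems \ref{thm:commutator} and \ref{thm:hameo}}\label{sec:proof2}

Fix a non-trivial commutator $f_0$ of two elements of $G^\infty$, and an element $b_0\in\K$ that displaces $\D(1/10)$ from itself.
Let $K$ be a constant for both in Proposition \ref{prop:LR}.
The next lemma produces elements whose powers are much cheaper to fragment than to write as products of commutators.
The idea of distributing a long product over disjoint copies of its support is due to Sikorav \cite{Si}; see also \cite{BIP}.

\begin{lemma}\label{lem:block}
Let $n\geq4$ be an integer, $k=n^3$, $a=3/(2k)$, and $0<\varepsilon\leq1/(2n^4)$.
There is $h\in G^\infty$ with the following properties.
\begin{enumerate}
\item It is a product of three conjugates of $f_0^{[\varepsilon a]}$ by elements of $G^\infty$ supported in the interior of $\D(a)$.
\item $|\nu_k(h)|\geq c_0$.
\item $\rho\|h^m\|_\rho\leq39K/n$ whenever $0\leq m\leq n^4$ and $\rho\leq a$.
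\end{enumerate}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:three} to $f_0^{[\varepsilon]}$ and rescale the result into $\D(a)$.
This gives $h=f_1f_2f_3$ satisfying (1), and (2) follows from Proposition \ref{prop:qm}(4).

Put $N=n^2$. Since $(N+1)a<1$, there are conjugates $b_1,\dots,b_N$ of $b_0^{[10a]}$ in $G^\infty$ such that the discs $b_l(\D(a))$ are pairwise disjoint.
Let $\rho\leq a$. By \eqref{eq:small}, $\rho\|b_l\|_\rho\leq10Ka$.

Set $F_i=\prod_{l=1}^Nb_lf_ib_l^{-1}$. We claim that
\[
 \rho\|f_i\|_\rho\leq Ka,\qquad\rho\|F_i\|_\rho\leq Ka.
\]
The first bound is \eqref{eq:small}.
The map $F_i$ is supported in $N$ disjoint smooth discs of area $\varepsilon a$, and joining them by thin bands gives a disc of area less than $2N\varepsilon a$.
If $\rho\geq2N\varepsilon a$, then $F_i$ is a $\rho$-piece and the second bound holds.
Otherwise \eqref{eq:small} gives $\rho\|F_i\|_\rho\leq2KN^2\varepsilon a\leq Ka$. This proves the claim.

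Write $m=Nm_1+m_0$ with $0\leq m_0,m_1\leq N$. Since the discs $b_l(\D(a))$ are disjoint,
\[
 \prod_{l=1}^Nb_lh^{m_1}b_l^{-1}=(F_1F_2F_3)^{m_1}.
\]
In the bi-invariant metric defined by $\|\cdot\|_\rho$, the $l$-th factor on the left is within $2\|b_l\|_\rho$ of $h^{m_1}$. Hence
\[
 \|h^m\|_\rho\leq2\sum_l\|b_l\|_\rho+m_1\sum_i\|F_i\|_\rho+m_0\sum_i\|f_i\|_\rho\leq\frac{26KNa}\rho.
\]
Since $26KNa=39K/n$, this is (3).
\end{proof}

Both theorems use the same infinite products.
Put $n_1=4$, $n_{j+1}=n_j^5$, $k_j=n_j^3$, and $a_j=3/(2k_j)$.
Choose a smooth closed disc $E_j$ of area $a_j$ in the annulus $\{2a_{j+1}<s<2a_j\}$.
Given numbers $0<\varepsilon_j\leq1/(2n_j^4)$, let $h_j$ be the element of Lemma \ref{lem:block} for $(n_j,\varepsilon_j)$, conjugated by an element of $G^\infty$ that carries $\D(a_j)$ to $E_j$.
It is a product of three commutators of diffeomorphisms supported in $E_j$.

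The discs $E_j$ are disjoint and shrink to the origin. So every sequence of integers $\mathbf m=(m_j)$ defines an element $g_{\mathbf m}=\prod_jh_j^{m_j}$ of $G$, and $\mathbf m\mapsto g_{\mathbf m}$ is a homomorphism.
The product of the factors of index greater than $j$ is supported in $\D(2a_{j+1})$, so $\nu_{k_j}$ vanishes on it.
Also $|\nu_{k_j}(h_i)|\leq5k_j$ for every $i$, since $h_i$ is a product of three commutators.
Additivity on commuting elements therefore gives
\begin{equation}\label{eq:charge}
 \frac{|\nu_{k_j}(g_{\mathbf m})|}{k_j}\geq\frac{c_0|m_j|}{k_j}-5\sum_{i<j}|m_i|.
\end{equation}

\subsection{Proof of Theorem \ref{thm:commutator}}

\begin{proof}
Take $\varepsilon_j=1/(2n_j^4)$. We first show that $g_{\mathbf m}\in N_{\varphi_0}$ whenever $m_j=O(n_j^4)$.
Since $N_{\varphi_0}$ is a group, we may assume that $0\leq m_j\leq n_j^4$.
Let $\rho\in(0,1]$. The factors with $2a_j<\rho$ together form one $\rho$-piece.
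Each factor with $a_j<\rho\leq2a_j$ is a $\rho$-piece, and Lemma \ref{lem:block}(3) applies to the factors with $\rho\leq a_j$. Thus
\[
 \rho\|g_{\mathbf m}\|_\rho\leq1+\sum_j\bigl(2a_j+39K/n_j\bigr),
\]
which is finite and independent of $\rho$.

For $x\in\R$, let $g(x)=g_{\mathbf m}$ with $m_j=\lfloor xn_j^4\rfloor$.
In $g(x)g(y)g(x+y)^{-1}$, every exponent is $0$ or $-1$.
On each $E_j$ this map is a product of three commutators supported in $E_j$, so it is a product of three commutators in $G$.
Hence $x\mapsto g(x)$ induces a homomorphism $\R\to N_{\varphi_0}/[G,G]$.

If $x\neq0$, the right-hand side of \eqref{eq:charge} is $c_0|x|n_j-O(n_j^{4/5})$, which tends to infinity.
On the other hand, a product $g$ of $L$ commutators satisfies $|\nu_k(g)|/k\leq2L$ for all $k$.
So $g(x)\notin[G,G]$, and the homomorphism is injective.
The last assertion of the theorem follows because every non-trivial $N_\varphi$ contains $N_{\varphi_0}$.
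\end{proof}

\subsection{Proof of Theorem \ref{thm:hameo}}

A \textit{hameomorphism} is the endpoint of a uniform limit of Hamiltonian isotopies whose Hamiltonians converge uniformly and are supported in a fixed compact subset of the interior of $\D$.
Its Calabi invariant is the limit of the Calabi invariants of their endpoints \cite{CHMSS1}.

\begin{proof}
Put $\rho_j=1/(2k_j)$. Choose positive integers $m_j$ inductively, so large that the right-hand side of \eqref{eq:charge} is at least $j\varphi(\rho_j)$.
This choice does not depend on the numbers $\varepsilon_j$.

Rescaling by $a$ multiplies the uniform norm of a Hamiltonian by $a$.
So by Lemma \ref{lem:block}(1), we can take $\varepsilon_j$ so small that $h_j^{m_j}$ is generated by a Hamiltonian supported in $E_j$ with uniform norm at most $2^{-j}$.
The partial sums of these Hamiltonians converge uniformly. So do their isotopies, since the discs $E_j$ are disjoint and shrink to a point.
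Thus $g_{\mathbf m}$ is a hameomorphism, and its Calabi invariant is zero because each $h_j$ lies in $\K$.

By Proposition \ref{prop:qm}(1) and (2),
\[
 \|g_{\mathbf m}\|_{\rho_j}\geq|\nu_{k_j}(g_{\mathbf m})|/k_j\geq j\varphi(\rho_j).
\]
Therefore $g_{\mathbf m}\notin N_\varphi$.
\end{proof}

\section{Proof of corollaries}\label{sec:cor}

\subsection{Proof of Corollary \ref{cor:smooth}}

\begin{proof}
If $\Cal(g)\neq0$, apply Theorem \ref{thm:weyl}.
If $\Cal(g)=0$, the upper bound is Proposition \ref{prop:LR}, and the lower bound holds because $\rho\|g\|_\rho$ is at least the area of the support.
The remaining assertions follow.
\end{proof}

\subsection{Proof of Corollary \ref{cor:order}}

\begin{proof}
If $\varphi=O(\psi)$, the inclusion is clear.
Suppose instead that $\varphi(\rho_j)/\psi(\rho_j)\to\infty$ for some sequence $\rho_j\to0$.
If $\rho\varphi(\rho)$ is bounded, then $\varphi$ has exact order $\rho^{-1}$, and every non-trivial element of $\K$ lies in $N_\varphi\setminus N_\psi$.
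So assume that $\rho\varphi(\rho)\to\infty$.

Choose a smooth function $H_0$ with compact support in $(\frac12,1)$, zero integral, and $H_0(\frac34)=1$.
Let $v$ be its total variation, and let $K$ be a constant for $T_{H_0}$ in Proposition \ref{prop:LR}. Put
\[
 a_j=\tfrac43\rho_j,\qquad m_j=\lceil\varphi(\rho_j)\rceil,\qquad H_j(s)=m_ja_jH_0(s/a_j).
\]
Then $T_{H_j}=(T_{H_0}^{[a_j]})^{m_j}$.
After passing to a subsequence, we may assume that $a_1\leq1$, $a_{j+1}\leq a_j/2$, and $2v\sum_{i<j}m_ia_i\leq m_ja_j$. Let $H=\sum_jH_j$ and $g=T_H$.

We estimate $\sum_{l\geq1}H(l\rho_j)$.
The function $H_j$ contributes $m_ja_j$, and the functions $H_i$ with $i>j$ contribute nothing.
For $i<j$, the function $H_i$ has zero integral, so its contribution is bounded in absolute value by its total variation $vm_ia_i$.
Theorem \ref{thm:twist} gives $\rho_j\|g\|_{\rho_j}\geq m_ja_j/2-3$. Hence $g\notin N_\psi$.

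For small $\rho$, let $J$ be the largest index with $a_J\geq\rho$.
The factors of index greater than $J$ form one $\rho$-piece. By \eqref{eq:small} and the regularity of $\varphi$,
\[
 \rho\|g\|_\rho\leq1+K\sum_{j\leq J}m_ja_j=O(m_Ja_J)=O\bigl(a_J\varphi(a_J)\bigr)=O\bigl(\rho\varphi(\rho)\bigr).
\]
Thus $g\in N_\varphi$.
\end{proof}

\subsection{Proof of Corollary \ref{cor:hofer}}

\begin{proof}
Let $h$ be the product given by Proposition \ref{prop:three} for $f=f_0^{[\varepsilon]}$.
By Proposition \ref{prop:qm}(1) and (2), $\|h^m\|_\rho\geq2c_0m/3$ for $\rho\leq1/2$.
The Hofer norm of $h^m$ is at most $3m\varepsilon$ times that of $f_0$.
Choose first $m$ large and then $\varepsilon$ small.
\end{proof}

\section{Problems}

Our proof of Theorem \ref{thm:weyl} shows that $\Lambda\geq1$ but does not compute $\Lambda$.

\begin{problem}
What is the value of $\Lambda$?
\end{problem}

The use of knots in $S^3$ ties the argument to planar surfaces.

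\begin{problem}
Does Theorem \ref{thm:weyl} hold for Hamiltonian diffeomorphisms of a compact surface of positive genus with non-empty boundary? Is the constant the same?
\end{problem}

By Theorem \ref{thm:commutator}, the growth of the profile does not characterize $[G,G]$. The proof produces a further necessary condition, namely $\nu_k(g)=O(k)$.

\begin{problem}
Does every $g\in N_{\varphi_0}$ with $\nu_k(g)=O(k)$ have a non-zero power in $[G,G]$?
\end{problem}

\end{document}
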